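# Beyond rigidity: irreducibility and rationality of moduli of irregular connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bloch and Esnault proved that an irreducible connection on a curve is determined by its formal types exactly when its index of rigidity is 2. We extend this to index $2-2p$. Under an arithmetic condition, which is automatic for $p=0$, the moduli space of irreducible connections with given formal types is irreducible and birational to the $p$-th symmetric power of a surface. On $\mathbb P^1$ it is rational. The rank, genus, ramification and Jordan structure are arbitrary, and the exponents need not be generic. We deduce that the irreducible locus of every wild character variety of primitive type is connected.

## 1. Introduction

Let $X$ be a smooth connected projective complex curve of genus $g$. Let $S\subset X$ be finite and nonempty, and put $U=X\setminus S$. A *formal type* $\tau=(M_s)_{s\in S}$ consists of a connection of rank $n\ge2$ on the punctured formal disc at each $s$. Let $\mathcal M(\tau)$ be the moduli space of irreducible connections on $U$ of type $\tau$ (see §4). Put
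$$\delta_s=\delta(M_s)=\tfrac12\bigl(n^2+\operatorname{irr}(\operatorname{End}M_s)-h^0(\operatorname{End}M_s)\bigr),\qquad p=1+n^2(g-1)+\sum_s\delta_s .$$
By the Euler–Poincaré formula, a connection of type $\tau$ has index of rigidity $2-2p$.

### Known results

Extending work of Katz [Ka], Bloch and Esnault [BE, Theorems 4.7 and 4.10] proved that a nonempty $\mathcal M(\tau)$ is a single point if and only if $p=0$. Their proof shows that $\mathcal M(\tau)$ is always smooth of dimension $2p$. Arinkin [Ar] and Deligne then classified the rigid connections. For $p>0$, the best results I know on the global structure are the following.

* **Regular singularities.** Connectedness of character varieties was proved for generic eigenvalues in [HLR, Le] and in further cases in [LL]. Shu [Sh] recently proved irreducibility for all tame character varieties. He does not treat the wild case.
* **Unramified irregular singularities.** Hiroe [Hi] proved connectedness for connections on the trivial bundle over $\mathbb P^1$. Point counts for generic types with regular leading terms are in [HMW].
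* **Birational models.** Apparent singularities give coordinates for generic Fuchsian systems [DM]. For irregular connections they give birational models in rank two: on $\mathbb P^1$ [DL], and in any genus for generic unramified types [KLSS].
* **Sheaves on surfaces.** Rains [R1, §6] treats the Higgs analogue on rational surfaces, using Hilbert schemes of points. His noncommutative theory [R2] describes two-dimensional moduli spaces of equations and gives existence results for irreducible equations.

### New results

For a formal connection $N$, let $\operatorname{res}N\in\mathbb C/\mathbb Z$ be the residue of the trace of a connection matrix. Let $d$ be the largest integer such that every $M_s$ has the form $N_s^{\oplus d}$, and put
$$\rho=\sum_s\operatorname{res}N_s\in\mathbb C/\mathbb Z .$$
If $\mathcal M(\tau)\neq\emptyset$, the residue theorem gives $d\rho=0$. Call $\tau$ *primitive* if $\rho$ has order exactly $d$.

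**Theorem A.** *Suppose that $\rho=\pm1/d$ and $\mathcal M(\tau)\ne\emptyset$. Then $\mathcal M(\tau)$ is irreducible, and a dense open subset of it is isomorphic to an open subset of $\operatorname{Sym}^p(X\times\mathbb A^1)$. Hence $\mathcal M(\tau)$ is birational to $\operatorname{Jac}(X)\times\mathbb P^{2p-g}$. If $X=\mathbb P^1$, it is rational.*

Thus a general connection is determined by its formal type together with $p$ freely chosen points of a surface.

For nonempty $\mathcal M(\tau)$, the hypothesis on $\rho$ is automatic when $d=1$. This holds, for example, if some indecomposable summand of some $M_s$ has multiplicity one. Moreover $d^2$ divides $p-1$, because $\delta(N^{\oplus d})=d^2\delta(N)$ and $\delta(N)$ is an integer by Proposition 2.2(d). So Theorem A is unconditional whenever $p-1$ is squarefree, that is, for $p=0,2,3,4,6,7,8,\dots$. The case $p=0$ is the rigidity theorem of [BE].

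**Theorem B.** *If $\tau$ is primitive, then $\mathcal M(\tau)$ is empty or irreducible. The same holds for the locus of irreducible Stokes local systems in the corresponding, possibly twisted, wild character variety.*

Call $\tau$ *generic* if $d\rho=0$ and $\sum_s\operatorname{res}M'_s\ne0$ for all subconnections $M_s'\subset M_s$ of a common rank $n'$ with $0<n'<n$. Generic types are primitive, and all connections of generic type are irreducible. So Theorem B covers all generic wild character varieties for $\mathrm{GL}_n$.

**Corollary C.** *Suppose $\rho=-1/d$.*

1. *Every irreducible connection of type $\tau$ has a cyclic vector, regular on $U$, whose Wronskian has at most $p$ zeros on $U$. In particular, every rigid irreducible connection has a cyclic vector without apparent singularities.*
2. *Suppose $\tau$ is generic and all $M_s$ are semisimple. Then a connection of type $\tau$ exists if and only if $p\geq 0$ and $H^1(X,E_b)=0$ for some member of the explicit family of vector bundles $E_b$ constructed in §5.*

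The rigid Fuchsian case of (1) is due to Oshima [Os]. I do not prove irreducibility for non-primitive types, or rationality when $\rho\ne\pm1/d$.

### Method and credit

We extend a connection to a bundle $E$ with $\chi(E)=1$ and use its section $v$ as a cyclic vector. This idea comes from separation of variables and from work of Saito and Szabó; see [KLSS].

We then study $(E,\nabla,v)$ modulo the changes $\nabla\mapsto\nabla+v\otimes\varphi$. These are the *feedback* transformations of control theory, and Lemma 3.2 is the controller normal form of that theory. The main new point is Proposition 3.1: near a singular point, all triples whose Wronskian has the largest possible pole are feedback equivalent. Reconstructing $\nabla$ then becomes a linear Mittag-Leffler problem.

Lemma 4.1 combines the Petri argument of Brill–Noether theory with the rank-one commutator argument of Laffey and Guralnick. The Galois conjugation in §6 is borrowed from the tame case [HR].

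## 2. Adapted lattices

Let $O=\mathbb C[[t]]$, $F=\mathbb C((t))$ and $\theta=t\partial_t$. In local computations $\nabla$ means $\nabla_{\partial_t}$, and $\nabla_\theta=t\nabla$. For an endomorphism $h$ we write $\nabla h=\nabla\circ h-h\circ\nabla$.

A *$\mathbb C$-lattice* in a finite-dimensional $F$-vector space is a $\mathbb C$-subspace lying between two $O$-lattices. For two $\mathbb C$-lattices put
$$[L:L']=\dim L/(L\cap L')-\dim L'/(L\cap L').$$

Let $(M,\nabla)$ be a connection of rank $n$ over $F$ and $\Lambda\subset M$ an $O$-lattice. Put $\mathfrak g=\operatorname{End}_O\Lambda$ and $G=\operatorname{Aut}_O\Lambda$. In a basis of $\Lambda$ write $\nabla=\partial_t+A$. The *polar part* is $A$ modulo $\mathfrak{gl}_n(O)$, and a change of basis conjugates it. Its conjugacy class $P$, the *polar orbit*, is a smooth irreducible variety with tangent space $(\nabla\mathfrak g+\mathfrak g)/\mathfrak g$. Put $\operatorname{res}\Lambda=\operatorname{Res}\operatorname{tr}A\,dt\in\mathbb C$.

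For $v\in\Lambda$ put
$$\operatorname{Wr}(v)=v\wedge\nabla v\wedge\dots\wedge\nabla^{n-1}v .$$
Its order is measured against $\det\Lambda$. The vector $v$ is *cyclic* if $\operatorname{Wr}(v)\neq0$.

**Lemma 2.1.** *Let $\eta_1,\dots,\eta_n\in\mathbb C((t^{1/r}))$ satisfy $\operatorname{ord}(\eta_\alpha-\eta_\beta)\le0$ for $\alpha\ne\beta$. Then $D(\eta)=\det\bigl((\theta+\eta_\alpha)^k1\bigr)_{\alpha,\,0\le k<n}$ has order $\sum_{\alpha<\beta}\operatorname{ord}(\eta_\alpha-\eta_\beta)$.*

*Proof.* Take symbols $f_\alpha$ with $\theta f_\alpha=\eta_\alpha f_\alpha$. Then $D(\eta)=W(f_1,\dots,f_n)/\prod f_\alpha$, where $W$ is the Wronskian for $\theta$. The identity $W(f_1,\dots,f_n)=f_1^n\,W\bigl(\theta(f_2/f_1),\dots,\theta(f_n/f_1)\bigr)$ gives
$$D(\eta)=\gamma_2\cdots\gamma_n\,D(\tilde\eta_2,\dots,\tilde\eta_n),\qquad \gamma_\alpha=\eta_\alpha-\eta_1,\quad \tilde\eta_\alpha=\gamma_\alpha+\theta\gamma_\alpha/\gamma_\alpha .$$
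Here $\theta\gamma_\alpha/\gamma_\alpha$ equals $\operatorname{ord}\gamma_\alpha$ plus terms of positive order. If $\operatorname{ord}(\eta_\alpha-\eta_\beta)=0$, then $\operatorname{ord}\gamma_\alpha=\operatorname{ord}\gamma_\beta$, since both are $\le 0$. So in all cases $\tilde\eta_\alpha-\tilde\eta_\beta$ has the same order as $\eta_\alpha-\eta_\beta$. Conclude by induction. ∎

By the Levelt–Turrittin theorem [Ma, Ch. III],
$$M=\bigoplus_iV_i((u_i)),\qquad u_i^{r_i}=t,\qquad \nabla_\theta=\theta+q_i+\lambda_i+N_i .$$
Here $q_i\in u_i^{-1}\mathbb C[u_i^{-1}]$ generates $\mathbb C((u_i))$ over $F$, $\lambda_i\in\mathbb C$, and $N_i\in\operatorname{End}V_i$ is nilpotent. For $i\ne i'$, either $q_i$ and $q_{i'}$ are not Galois conjugate, or $q_i=q_{i'}$ and $\lambda_i-\lambda_{i'}\notin\frac1{r_i}\mathbb Z$. The subconnections of $M$ are the $\bigoplus V_i'((u_i))$ with $V_i'$ stable under $N_i$.

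Write $V_i=\bigoplus_{j\ge1}V_{ij}$, where $N_i$ kills $V_{i1}$ and embeds $V_{i,j+1}$ in $V_{ij}$. Put $m_{ij}=\dim V_{ij}$. The indecomposable summands of $M$ have multiplicities $m_{ij}-m_{i,j+1}$. So $M$ is the $d$-th direct power of a connection exactly when $d$ divides all $m_{ij}$.

An *adapted lattice* is one of the form
$$\Lambda=\bigoplus_{i,j}u_i^{c_{ij}}V_{ij}[[u_i]],\qquad c_{ij}\in\mathbb Z,\quad c_{i,j+1}-c_{ij}\ge n .$$
It satisfies
$$\operatorname{res}\Lambda=\sum_{i,j}m_{ij}\Bigl(c_{ij}+r_i\lambda_i+\frac{r_i-1}2\Bigr).\tag{2.1}$$
The gap condition does not restrict the values of (2.1). Indeed, replacing arbitrary integers $c_{ij}$ by $c_{ij}+k\bigl(nj-r_i\sum_{i',j'}j'm_{i'j'}\bigr)$ leaves the sum unchanged, and creates the gaps for $k\gg0$.

**Proposition 2.2.** *Let $\Lambda$ be adapted.*

* (a) *Every horizontal endomorphism of $M$ lies in $\mathfrak g$.*
* (b) *We have $t^k\mathfrak g\subset\nabla(t^k\mathfrak g)$ for $k=0$ and for all $k\gg0$.*
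* (c) *The polar orbit has dimension $2\delta(M)$.*
* (d) *There are a connection $\nabla'\in\nabla+\mathfrak g$ and $v\in\Lambda$ whose Wronskian for $\nabla'$ has order $-\delta(M)$.*

*Proof.* Filter $M$ by giving $u_i^{c_{ij}+a}V_{ij}$ weight $a/r_i$. Then $\Lambda$ is the part of weight $\geq0$. Let $\mathfrak g_{\ge\kappa}$ be the induced filtration of $\operatorname{End}M$. We have
$$\mathfrak g_{\ge0}\subset\mathfrak g,\qquad t\mathfrak g\subset\mathfrak g_{>0}.\tag{2.2}$$

Let $F'=\mathbb C((t^{1/r}))$, with $r$ a common multiple of the $r_i$. Then $M\otimes F'=\bigoplus_{i,\sigma}V_i\otimes F'$, where $\sigma$ runs over the $F$-embeddings of $\mathbb C((u_i))$ in $F'$. This splitting respects the filtration. Indeed, after rescaling basis vectors to weight zero, the change of basis is a Vandermonde matrix of roots of unity.

Let $Q=\bigoplus q_i\in\operatorname{End}M$. We obtain a splitting, compatible with $\nabla$ and the filtration,
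$$\operatorname{End}M=\mathfrak m\oplus\bigoplus_{q_i=q_{i'}}\operatorname{Hom}(V_{i'},V_i)((u_i)),\qquad \mathfrak m=\operatorname{im}(\operatorname{ad}Q).$$
We examine $\nabla_\theta$ on each piece.

* On $\mathfrak m$, the operator $(\operatorname{ad}Q)^{-1}$ strictly raises the filtration, and $\nabla_\theta-\operatorname{ad}Q$ does not lower it. So $\nabla_\theta$ is bijective, and $\nabla_\theta\mathfrak m_{\ge\kappa}=[Q,\mathfrak m_{\ge\kappa}]\supset\mathfrak m_{\ge\kappa}$. The index of this inclusion is $-\operatorname{ord}\det(\operatorname{ad}Q|_{\mathfrak m})=\operatorname{irr}(\operatorname{End}M)$.
* On $\operatorname{Hom}(V_{i'},V_i)u_i^l$, the operator $\nabla_\theta$ is the scalar $l/r_i+\lambda_i-\lambda_{i'}$ plus a nilpotent operator raising the filtration. It is a filtered automorphism unless $i=i'$ and $l=0$.
* On $\operatorname{End}V_i$ it is $\operatorname{ad}N_i$. The part of weight $\ge0$ is the parabolic subalgebra $\mathfrak p$ preserving all $\ker N_i^j$. The part of weight $>0$ is its nilradical $\mathfrak n$. The centralizer of $N_i$ lies in $\mathfrak p$ and has dimension $\sum_jm_{ij}^2=\dim\mathfrak p-\dim\mathfrak n$. Hence $[N_i,\mathfrak p]=\mathfrak n$.

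It follows that $\ker\nabla\subset\mathfrak g_{\ge0}$ and that $h^0:=h^0(\operatorname{End}M)=\sum m_{ij}^2$. It also follows that $\nabla_\theta\mathfrak g_{\ge0}\supset\mathfrak g_{>0}$, and that
$$\nabla_\theta\mathfrak g_{\ge\kappa}\supset\mathfrak g_{\ge\kappa}\quad\text{for }\kappa\gg0,\text{ and for all }\kappa>0\text{ if }M\text{ is semisimple}.\tag{2.3}$$
With (2.2), this proves (a) and (b).

The index $[\nabla_\theta L:L]$ is the same for all $\mathbb C$-lattices $L$ containing $\ker\nabla$. For $L=\mathfrak g_{\ge0}$ it equals $\operatorname{irr}(\operatorname{End}M)-h^0$. Therefore
$$\dim P=[\nabla\mathfrak g:\mathfrak g]=n^2+[\nabla_\theta\mathfrak g:\mathfrak g]=2\delta(M),$$
which is (c).

For (d), the gap condition gives $\bigoplus N_i\in t\mathfrak g$. Put $\nabla'=\nabla-t^{-1}\bigoplus N_i$. Choose bases $w_{ija}$ $(0\le a<m_{ij})$ of the $V_{ij}$ and put $v=\sum u_i^{c_{ij}+a}w_{ija}$.

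The $\sigma$-components of the summands of $v$ form a basis $\epsilon_\alpha$ of $M\otimes F'$, indexed by $\alpha=(i,j,a,\sigma)$. We have $v=\sum\epsilon_\alpha$ and
$$\nabla'_\theta\epsilon_\alpha=\eta_\alpha\epsilon_\alpha,\qquad\eta_\alpha=\sigma q_i+\lambda_i+(c_{ij}+a)/r_i .$$
The $\eta_\alpha$ are pairwise distinct elements of $\mathbb C[t^{-1/r}]$. By Lemma 2.1, $D(\eta)$ has order $-\frac12\operatorname{irr}(\operatorname{End}M)$.

Now $\operatorname{Wr}(v)=t^{-n(n-1)/2}D(\eta)\bigwedge\epsilon_\alpha$. The weight of $\bigwedge\epsilon_\alpha$ is $\frac12\sum m_{ij}(m_{ij}-1)$. The weight of a generator of $\det\Lambda$ is $\frac12\sum m_{ij}(r_i-1)$. Their difference is $\frac12(h^0-n)$. Thus
$$\operatorname{ord}\operatorname{Wr}(v)=\tfrac12\bigl(-n(n-1)-\operatorname{irr}(\operatorname{End}M)+h^0-n\bigr)=-\delta(M).\qquad∎$$

**Lemma 2.3.** *Let $\Lambda$ be adapted. Consider a family of connections on $\Lambda$ with polar parts in $P$, over a scheme $T$ of finite type. The members gauge equivalent to $\nabla$ under $G$ form an open subset of $T$. Over this subset the family is étale locally gauge equivalent to the constant family. If $M$ is semisimple, this subset is all of $T$.*

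*Proof.* Fix $k\gg0$. If $h\in t^k\mathfrak g$, use (b) to write $h=\nabla a$ with $a\in t^k\mathfrak g$. Then
$$(1+a)(\nabla+h)(1+a)^{-1}=\nabla+ah(1+a)^{-1}\in\nabla+t^{2k}\mathfrak g .$$
Iterating shows that $\nabla+h$ is equivalent to $\nabla$. This works with coefficients in any $\mathbb C$-algebra, by solving $h=\nabla a$ term by term.

The connections with polar part in $P$, taken modulo $t^k\mathfrak g$, form a smooth variety. Since $\mathfrak g\subset\nabla\mathfrak g$, the orbit of $\nabla$ in this variety is open. The orbit map from a finite-dimensional quotient of $G$ is smooth, so it has étale local sections. This proves the first two assertions.

If $M$ is semisimple and $h\in\mathfrak g$, apply the same iteration to $\nabla_\theta+th$, using the filtration $\mathfrak g_{\ge\kappa}$ together with (2.2) and (2.3). ∎

## 3. Feedback equivalence

A *local triple* $(\Lambda,\nabla,v)$ consists of a free $O$-module $\Lambda$ of rank $n$, a connection on $M=\Lambda\otimes F$, and a cyclic vector $v\in\Lambda$. A *feedback* replaces $\nabla$ by $\nabla+v\otimes\varphi$ with $\varphi\in\Lambda^\vee$. It changes neither the polar part nor $\operatorname{Wr}(v)$. Two triples are *equivalent* if they become isomorphic after a feedback.

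**Proposition 3.1.** *A local triple with polar orbit $P$ satisfies $\operatorname{ord}\operatorname{Wr}(v)\ge-\frac12\dim P$. Any two triples with polar orbit $P$ for which equality holds are equivalent.*

We call a triple *extremal* if equality holds.

*Proof.* Fix $\Lambda=O^n$. The group $H=G\ltimes\Lambda^\vee$ acts on pairs $(\nabla,v)$ by
$$(\gamma,\varphi)\cdot(\nabla,v)=\bigl(\gamma(\nabla+v\otimes\varphi)\gamma^{-1},\ \gamma v\bigr).$$
The derivative of the orbit map is the restriction to $\mathfrak g\oplus\Lambda^\vee$ of
$$\Phi:\operatorname{End}M\oplus M^\vee\to\operatorname{End}M\oplus M,\qquad(h,\varphi)\mapsto(\ell,w)=(-\nabla h+v\otimes\varphi,\ hv).$$

*Step 1: the index of $\Phi$.* Put $v_j=\nabla^jv$ and $L=\bigoplus_{j<n}Ov_j$, and write $v_n=\sum_{j<n}a_jv_j$. Use the coordinates $h_j=h(v_j)$, $\varphi_j=\varphi(v_j)$ and $\ell_j=\ell(v_j)$, and expand all vectors in the basis $(v_j)$. Then
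$$w=h_0,\qquad \ell_j=h_{j+1}-\nabla h_j+\varphi_jv\quad(0\le j<n),\qquad\text{where }h_n=\sum_{j<n}a_jh_j .$$

The substitution $(\varphi,h_0,\dots,h_{n-1})\mapsto(\varphi,w,\ell_0,\dots,\ell_{n-2})$ is unitriangular, with differential operators as entries. When $w=\ell_0=\dots=\ell_{n-2}=0$, we find
$$h_j=-\sum_{i<j}\nabla^{j-1-i}(\varphi_iv)\quad(j<n),\qquad \ell_{n-1}=\sum_{i<n}\nabla^{n-1-i}(\varphi_iv)+\sum_{j<n}a_jh_j .$$
So $\varphi_i$ contributes to $\ell_{n-1}$ the term $\varphi_iv_{n-1-i}$, plus terms in the $v_j$ with $j<n-1-i$. Hence replacing $\varphi$ by $\ell_{n-1}$ is again unitriangular, after reordering coordinates.

A unitriangular substitution is a product of shears $(a,b)\mapsto(a,b+Da)$, with $D$ a differential operator. Such a shear preserves a lattice $L_1\oplus L_2$ with $DL_1\subset L_2$. So it moves every $\mathbb C$-lattice to one of relative index zero. Therefore $\Phi$ is bijective and
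$$[\operatorname{End}L\oplus L:\Phi(\operatorname{End}L\oplus L^\vee)]=0 .$$

Let $\omega=\operatorname{ord}\operatorname{Wr}(v)=[\Lambda:L]$. Then $[\Lambda^\vee:L^\vee]=-\omega$ and $[\mathfrak g:\operatorname{End}L]=0$. So $[\mathfrak g\oplus\Lambda:\Phi(\mathfrak g\oplus\Lambda^\vee)]=2\omega$. It follows that the inclusion
$$\Phi(\mathfrak g\oplus\Lambda^\vee)\subset(\nabla\mathfrak g+\mathfrak g)\oplus\Lambda\tag{3.1}$$
has codimension $\dim P+2\omega$. This proves the inequality.

*Step 2: extremal triples.* Let $Y_k$ be the variety of pairs $(\nabla,v)$ modulo $t^k$ with polar part in $P$. It is smooth and irreducible. The group $H$ acts on it through the algebraic group $H_k=H\bmod t^{k+c}$, where $c\geq1$ bounds the pole order.

For an extremal triple, (3.1) is an equality, so its orbit in $Y_k$ is open. Two extremal triples therefore have the same orbit in every $Y_k$.

The elements of $H_k$ carrying the first to the second form a nonempty coset $T_k$ of a closed subgroup. For fixed $k$, the images of the $T_l$ $(l\ge k)$ in $T_k$ form a decreasing sequence of nonempty closed subsets, which must stabilize. Hence $\varprojlim T_k\ne\emptyset$, and any element of this limit is an equivalence. ∎

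**Lemma 3.2.** *Let $(\mathcal F,\partial)$ be a commutative differential ring, and let $(M,\nabla)$ be a differential module with basis $v,\nabla v,\dots,\nabla^{n-1}v$. There is a unique isomorphism $M\cong\mathcal F^n$ that takes $v$ to $e=(0,\dots,0,1)$ and takes $\nabla$ to $\nabla_0+e\otimes\varphi$ for some covector $\varphi$, where*
$$\nabla_0(z_0,\dots,z_{n-1})=(\partial z_0-z_1,\ \dots,\ \partial z_{n-2}-z_{n-1},\ \partial z_{n-1}).$$

*Proof.* The coordinates $z_j\in M^\vee$ must satisfy $z_{j+1}=\nabla z_j$ for the dual connection, together with $z_j(v)=0$ for $j<n-1$ and $z_{n-1}(v)=1$. By the Leibniz rule, the latter conditions say that $z_0(\nabla^jv)=0$ for $j<n-1$ and $z_0(\nabla^{n-1}v)=(-1)^{n-1}$. This determines $z_0$. The matrix $\bigl(z_j(\nabla^iv)\bigr)$ is then antitriangular with antidiagonal entries $\pm1$, so the $z_j$ form a basis. ∎

Apply this to $F$ with $\partial=d/df$ for a nonconstant $f$. From now on we absorb $df$ into $\varphi$, so that $\varphi$ takes values in 1-forms. By uniqueness, a feedback does not change the isomorphism of Lemma 3.2. So an equivalence class of local triples is the same thing as a pair
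$$(\Lambda,\ \varphi\bmod\Lambda^\vee dt),\qquad e\in\Lambda\subset F^n .$$
We call such a pair a *local class*.

The Wronskian of $e$ for $\partial$ is $\pm1$, and the matrix of $\nabla_0$ has trace zero. Hence
$$\operatorname{ord}\operatorname{Wr}(e)=[\Lambda:O^n]+\tbinom n2\operatorname{ord}df,\qquad \operatorname{Res}\varphi(e)=\operatorname{res}\Lambda+[\Lambda:O^n].\tag{3.2}$$
The second formula also holds with coefficients in $R=\mathbb C[\varepsilon]/\varepsilon^m$, with the index computed modulo $\varepsilon$. This is because, for $\Delta\in R((t))^\times$, the residue of $d\Delta/\Delta$ is the order of $\Delta\bmod\varepsilon$.

For $z\in F$ write $J(z)=(z,z',\dots,z^{(n-1)})$.

**Lemma 3.3.** *Take $f=t$. The local classes with no pole and with $\operatorname{ord}\operatorname{Wr}=1$ are in bijection with $y\in\mathbb C$. The class $C_y$ is given by the lattice with basis*
$$J(t^{-1}+y),\ J(t),\ \dots,\ J(t^{n-1})$$
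*and the connection for which this basis is horizontal.*

*Proof.* Recall that Laurent series of distinct orders $k_1,\dots,k_n$ have a Wronskian of order $\sum k_i-\binom n2$.

The horizontal sections of $\nabla_0+e\otimes\varphi$ are the $J(z)$, where $z$ solves a monic scalar equation of order $n$. So a lattice on which there is no pole has a basis $J(z_1),\dots,J(z_n)$, with the $z_i$ of orders $k_1<\dots<k_n$. By Cramer's rule, the coordinates of $e$ in this basis have orders $n-1-k_i$.

Thus $e\in\Lambda$ means $k_n\le n-1$, and $\operatorname{ord}\operatorname{Wr}(e)=1$ means $\sum k_i=\binom n2-1$. Together these are equivalent to $(k_i)=(-1,1,2,\dots,n-1)$. In that case $e\notin t\Lambda$, and all $z_i$ lie in $Z_y=\mathbb C(t^{-1}+y)+tO$ for a unique $y$.

Any $n$ elements of $Z_y$ have a Wronskian of order $\ge-1$. By Cramer's rule, $\Lambda$ is therefore the $O$-span of $J(Z_y)$, and it depends only on $y$. Two of our connections with no pole on $\Lambda$ differ by $e\otimes\psi\in\mathfrak g\,dt$. Since $e\notin t\Lambda$, this gives $\psi\in\Lambda^\vee dt$. So the class depends only on $y$.

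Finally, if two different values of $y$ gave the same lattice, it would contain $J(t^{-1}),J(1),\dots,J(t^{n-2})$. Their determinant has order $-n<-1$, which is impossible. ∎

## 4. The moduli space

A *family of type $\tau$* over $T$ is a relative connection on $U\times T$ whose restriction to each punctured formal disc is, étale locally on $T$, the constant family $M_s$.

Choose adapted lattices $\Lambda_s\subset M_s$, with polar orbits $P_s$. Every automorphism of the constant family preserves $\Lambda_s$: apply linear forms $\mathcal O(T)\to\mathbb C$ to its coefficients and use Proposition 2.2(a). By formal gluing [BL], each family therefore extends canonically to a family $(E,\nabla)$ on $X$, with
$$\deg E=-\sum_s\operatorname{res}\Lambda_s .$$
By Lemma 2.3, this identifies families of type $\tau$ with an open substack of the stack of pairs $(E,\nabla)$ with polar parts in the $P_s$.

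Irreducibility is also an open condition. Indeed, an invariant subbundle has degree $-\sum\operatorname{res}(\Lambda_s\cap M_s')$ for some subconnections $M'_s\subset M_s$. By the description of subconnections in §2, this takes only finitely many values. Properness of Quot schemes then shows that the reducible locus is closed.

An irreducible $(E,\nabla)$ is stable. So $\mathcal M(\tau)$ is a locally closed subscheme of Simpson's quasi-projective moduli scheme of stable connections with bounded poles, and it has universal families étale locally [Si, Theorem 4.7]. It does not depend on the lattices.

We use one result from [BE, proof of Theorem 4.10]. For irreducible $M$, the functor of deformations with constant formal type is smooth, with tangent space $H^1(X,j_{!*}\operatorname{End}M)$, where $j:U\hookrightarrow X$. Thus $\mathcal M(\tau)$ is smooth of pure dimension $2p$.

**Lemma 4.1.** *On a dense open subset of $\mathcal M(\tau)$, either $H^0(E)=0$ or $H^1(E)=0$.*

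*Proof.* Take a point near which $h^0(E)$ is constant. Such points form a dense open set.

Let $\mathcal N\subset\mathcal End(E)\otimes\Omega(*S)$ be the sheaf of sections whose polar part at each $s$ is tangent to $P_s$. It contains $\mathcal End(E)\otimes\Omega$, and the quotient is the sum of these tangent spaces. By Serre duality, $H^1(\mathcal N)^*$ is the space $\mathfrak a$ of $h\in H^0(\mathcal End\,E)$ such that $\operatorname{Res}_s\operatorname{tr}(h\nabla a)=0$ for all $s$ and all regular local endomorphisms $a$ at $s$. Integration by parts shows that this condition means that $\nabla h$ has no pole. It also shows that the transpose of
$$\nabla:H^1(\mathcal End\,E)\to H^1(\mathcal N)\tag{4.1}$$
is $-\nabla:\mathfrak a\to H^0(\mathcal End(E)\otimes\Omega)$.

Let the Čech cocycle $\xi=(\xi_{ij})$ lie in the kernel of (4.1), so that $\nabla\xi_{ij}=b_i-b_j$ with $b_i$ local sections of $\mathcal N$. The connections $\nabla+\varepsilon b_i$ glue on the first-order deformation of $E$ defined by $\xi$. Their polar parts lie in the $P_s$, so they give a tangent vector to $\mathcal M(\tau)$. Since $\mathcal M(\tau)$ is reduced and $h^0(E)$ is locally constant, every $v\in H^0(E)$ extends along this tangent vector. That is, $\xi v=0$ in $H^1(E)$.

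Now suppose there are nonzero $v\in H^0(E)$ and $\varphi\in H^0(E^\vee\otimes\Omega)=H^1(E)^*$. Then $v\otimes\varphi$ annihilates the kernel of (4.1). Hence
$$\nabla h=v\otimes\varphi\quad\text{for some }h\in H^0(\mathcal End\,E).$$
The characteristic polynomial of $h$ is constant. After subtracting an eigenvalue, $h$ is singular, and it is nonzero because $\nabla h\neq0$.

Work over the function field. If $\varphi$ vanishes on $\ker h$, then $\ker h$ is $\nabla$-stable. Otherwise choose $m\in\ker h$ with $\varphi(m)\ne0$. Then $-h(\nabla m)=v\otimes\varphi(m)$, so $v\in\operatorname{im}h$, and so $\operatorname{im}h$ is $\nabla$-stable. Both cases contradict irreducibility. ∎

## 5. Proof of Theorem A and Corollary C

Duality of connections replaces $\rho$ by $-\rho$, so we may assume $\rho=-1/d$. The integer $d$ is the greatest common divisor of all the $m_{ij}$ at all points of $S$. By (2.1), the sum $\sum_s\operatorname{res}\Lambda_s$ can be given any value in $-1+d\mathbb Z$. Since $d$ divides $n$, we can choose the lattices so that
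$$\deg E=-\sum_s\operatorname{res}\Lambda_s=1+n(g-1),\qquad\text{that is,}\qquad\chi(E)=1.\tag{5.1}$$

Let $(E,\nabla)\in\mathcal M(\tau)$ and $0\ne v\in H^0(E)$. By irreducibility, $v$ is cyclic. By Propositions 2.2(c) and 3.1, its Wronskian is a regular section of
$$\det E\otimes\Omega^{n(n-1)/2}\Bigl(\sum_s\delta_s\,s\Bigr).$$
This line bundle has degree $p$, which proves Corollary C(1).

By Lemma 4.1, the open set $\mathcal M^\circ$ where $H^1(E)=0$ is dense. On it $v$ is unique up to a scalar, and the divisor of the above section defines a morphism
$$\operatorname{App}:\mathcal M^\circ\to\operatorname{Sym}^pX .$$

### Gluing

Let $K=\mathbb C(X)$. Fix a nonconstant $f\in K$ and a finite set $\Sigma\supset S$ outside which $f$ is regular and étale. Put $\delta_x=0$ for $x\notin S$.

A *system* is a collection of local classes $(\Lambda_x,\varphi_x)_{x\in X}$, taken with respect to $d/df$, that equals $(O_x^n,0)$ for almost all $x$. The lattices define a vector bundle $E\subset K^n$ with a section $e$. A *solution* of the system is a rational 1-form-valued covector $\varphi$ with
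$$\varphi\equiv\varphi_x\pmod{\Lambda_x^\vee\otimes\Omega}\quad\text{for all }x .$$
By Lemma 3.2, giving a global triple $(E,\nabla,v)$ with $v$ cyclic, up to isomorphism, is the same as giving a system together with a solution.

**Lemma 5.1.** *Suppose that $H^0(E)=\mathbb Ce$, $H^1(E)=0$ and $\sum_x\operatorname{Res}_x\varphi_x(e)=0$. Then the system has a unique solution. The same holds for a family of systems over a variety or an Artin local scheme $T$, provided the cohomological conditions hold on the fibres and the residue sum vanishes in $\mathcal O(T)$.*

*Proof.* The principal parts $\varphi_x$ define a class in $H^1(E^\vee\otimes\Omega)=H^0(E)^*$, which is the obstruction to a solution. Its value on $e$ is the residue sum. Two solutions differ by an element of $H^0(E^\vee\otimes\Omega)=H^1(E)^*=0$.

In a family $\pi:X\times T\to T$, cohomology and base change gives $R\pi_*E=\mathcal O_Te$. The same argument then applies, using relative duality. ∎

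### Density

Let $\mathcal M^{\circ\circ}\subset\mathcal M^\circ$ be the open set where $\operatorname{App}$ is reduced and disjoint from $\Sigma$. The next lemma ensures that no component is missed.

**Lemma 5.2.** *The set $\mathcal M^{\circ\circ}$ is dense in $\mathcal M(\tau)$.*

*Proof.* Let $Z$ be a connected component of $\mathcal M^\circ$. It is smooth, hence irreducible.

*Step 1: local deformations globalize.* Take $(E,\nabla)\in Z$ and $x\in X$. Let $(\nabla_\varepsilon,v_\varepsilon)$ be a deformation over $\mathbb C[[\varepsilon]]$ of the local triple at $x$, with fixed lattice and fixed polar part.

Over $R=\mathbb C[\varepsilon]/\varepsilon^m$ its Wronskian is a unit of $R((t))$, so Lemma 3.2 gives a local class over $R$. Substitute this class for the $x$-component of the constant system of $(E,\nabla,v)$. By (3.2), the residue sum is unchanged, so it is zero. Lemma 5.1 then gives a deformation of $(E,\nabla,v)$ over $R$ with polar parts in the $P_s$. By the openness statements of §4, this is an $R$-point of $Z$.

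By uniqueness these points are compatible as $m$ grows, so they define an arc $\operatorname{Spec}\mathbb C[[\varepsilon]]\to Z$. Feedback preserves Wronskians. Hence, along this arc, the divisor $\operatorname{App}$ is cut out near $x$ by $t^{\delta_x}\operatorname{Wr}(v_\varepsilon)\in\mathbb C[[t,\varepsilon]]$.

*Step 2: moving off $\Sigma$.* Let $x\in\Sigma$. There is a pair $(\nabla',v')$ on the same local lattice, with the same polar part, whose Wronskian has order $-\delta_x$. For $x\in S$ this is Proposition 2.2(d). For $x\notin S$, take $\nabla'=\nabla$ and $v'=(1,t,\dots,t^{n-1})$ in a horizontal basis.

Apply Step 1 to $(1-\varepsilon)(\nabla,v)+\varepsilon(\nabla',v')$. The value of $t^{\delta_x}\operatorname{Wr}(v_\varepsilon)$ at $t=0$ is a polynomial in $\varepsilon$ that is nonzero at $\varepsilon=1$. So the closed condition $x\in\operatorname{App}$ does not hold on all of $Z$.

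*Step 3: separating multiple points.* Choose a point of $Z$ where $\operatorname{App}$ avoids $\Sigma$ and has the largest number of distinct points attained on $Z$. Both conditions define nonempty open sets. Suppose that some $x$ has multiplicity $\mu\ge2$.

In a suitable horizontal basis at $x$, the coordinates of $v$ have orders $0\le a_1<\dots<a_n$, and $\mu=\sum(a_i-i+1)$. Let $i$ be minimal with $a_i>i-1$, and add $\varepsilon t^{a_i-1}$ to the $i$-th coordinate. Since $a_i-1$ is not among the $a_j$, we get
$$\operatorname{Wr}(v_\varepsilon)=t^{\mu-1}(t\,w_1+\varepsilon\,w_2),\qquad w_1,w_2\in O^\times .$$
At the generic point of the resulting arc, $x$ splits into two distinct points. This contradicts maximality. ∎

### The parametrization

Assume $p\ge0$. Let $B\subset\operatorname{Sym}^p\bigl((X\setminus\Sigma)\times\mathbb A^1\bigr)$ be the open set of $b=\{(x_i,y_i)\}$ with the $x_i$ distinct. It is smooth and irreducible. To $b$ we attach the following system.

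* At $s\in S$, take the extremal class with polar orbit $P_s$. It exists by Proposition 2.2 and is unique by Proposition 3.1.
* At $x_i$, take the class $C_{y_i}$ of Lemma 3.3, for the coordinate $t=f-f(x_i)$.
* At every other point, take the extremal class with no pole. Outside $\Sigma$ it is $(O_x^n,0)$.

Let $E_b$ be the resulting bundle. Summing the first formula of (3.2) over $X$ gives
$$\deg E_b=p-\sum_s\delta_s-n(n-1)(g-1)=1+n(g-1).$$
So $\chi(E_b)=1$. By the second formula of (3.2) and by (5.1), the residue sum is $\sum_s\operatorname{res}\Lambda_s+\deg E_b=0$.

These systems form an algebraic family. The classes at $\Sigma$ are constant. On the étale cover of $B$ that orders the points, the basis in Lemma 3.3 is algebraic in $(t,y_i)$, and its determinant is $t^{-1}$ times a unit along $t=0$. The construction is symmetric in the points.

Let $B^\circ\subset B$ be the open set where $H^1(E_b)=0$. Over $B^\circ$, Lemma 5.1 gives an algebraic family $(E_b,\nabla_b)$ with no poles on $U$ and with polar parts in the $P_s$. Let $B_\tau\subset B^\circ$ be the locus where $(E_b,\nabla_b)$ is irreducible and is isomorphic at each $s$ to $\Lambda_s$ with its given connection. This locus is open, by Lemma 2.3 and §4. We obtain a morphism
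$$B_\tau\longrightarrow\mathcal M^{\circ\circ}.$$

This morphism is bijective. A point of $\mathcal M^{\circ\circ}$ determines $(E,\nabla,v)$ up to isomorphism, and hence a system with a solution. By Proposition 3.1 and Lemma 3.3, this is the system of exactly one $b\in B$. We have $b\in B^\circ$, and the solution is $\nabla_b$ by the uniqueness in Lemma 5.1.

If $\mathcal M(\tau)\neq\emptyset$, Lemma 5.2 shows that $B_\tau$ is nonempty and has dense image. Since $B_\tau$ is irreducible, so is $\mathcal M(\tau)$. A bijective morphism of smooth irreducible complex varieties is an isomorphism, so $\mathcal M^{\circ\circ}\cong B_\tau$.

Finally, interpolating the $y_i$ by a polynomial in $f$ of degree $<p$ shows that $B$ is birational to $\operatorname{Sym}^pX\times\mathbb A^p$. The formula for $p$ gives $p\ge g$ when $g\geq1$. So the Abel–Jacobi map makes $\operatorname{Sym}^pX$ birational to $\operatorname{Jac}(X)\times\mathbb P^{p-g}$. This proves Theorem A. ∎

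For Corollary C(2), suppose the $M_s$ are semisimple and $\tau$ is generic. By Lemma 2.3, every $(E_b,\nabla_b)$ with $b\in B^\circ$ has the prescribed local forms. It is irreducible by genericity and the residue theorem. So $B_\tau=B^\circ$, and $\mathcal M(\tau)\ne\emptyset$ exactly when $p\ge0$ and $B^\circ\ne\emptyset$. ∎

## 6. Proof of Theorem B

We use the following standard facts about the irregular Riemann–Hilbert correspondence.

1. A formal connection is equivalent to a vector space graded by exponential factors, together with a formal monodromy. This equivalence respects direct sums. Connections of type $\tau$ are equivalent to Stokes local systems with the exponential factors and formal monodromy classes of $\tau$ [Ma, Ch. III–IV; BY].
2. The irreducible Stokes local systems of type $\tau$ form a smooth variety $\mathcal M_B(\tau)$. It parametrizes, up to change of bases, irreducible tuples of monodromy, connection, Stokes and formal monodromy matrices satisfying one product relation [BY]. The block shapes of these matrices and the relation are defined over $\mathbb Q$. Only the classes of the formal monodromies involve other constants.
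3. Stokes data vary holomorphically in a holomorphic family with constant formal type (Sibuya; see [BV]).

Thus $\mathcal M(\tau)\to\mathcal M_B(\tau)$ is a holomorphic bijection of complex manifolds whose source has pure dimension. It is therefore biholomorphic. Both varieties are smooth, so one is irreducible if and only if the other is.

Let $\sigma$ be a field automorphism of $\mathbb C$. Define $\tau^\sigma$ by keeping the curve and the exponential factors, and applying $\sigma$ to the entries of the formal monodromies. By (2), $\mathcal M_B(\tau^\sigma)$ is the $\sigma$-conjugate of $\mathcal M_B(\tau)$, so the two are isomorphic as abstract schemes. By (1), $\tau^\sigma$ has the same $d$ as $\tau$.

The number $\zeta(\tau)=\exp(-2\pi i\rho)$ is the product of the determinants of the formal monodromies of the $N_s$. Hence $\zeta(\tau^\sigma)=\sigma(\zeta(\tau))$.

If $\tau$ is primitive, then $\zeta(\tau)$ is a primitive $d$-th root of unity. Choose $\sigma$ taking it to $\exp(2\pi i/d)$. Then $\tau^\sigma$ has $\rho=-1/d$, so $\mathcal M(\tau^\sigma)$ is empty or irreducible by Theorem A. The same then holds for $\mathcal M_B(\tau^\sigma)$, for $\mathcal M_B(\tau)$, and for $\mathcal M(\tau)$. ∎
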